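\documentclass[reqno,11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Haus}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\Nash}{\mathcal N}
\newcommand{\Lin}{{\rm Lin}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{main}{Main Theorem}

\title{The volume sphere theorem with a universal constant\\ in a non-smooth setting}
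\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that there is a number $\eps>0$, independent of the dimension, such that every non-collapsed $RCD(n-1,n)$ space with at least $1-\eps$ times the volume of the unit sphere is homeomorphic to $S^n$, and diffeomorphic to it if the space is a Riemannian manifold. The same $\eps$ works for the analogous characterizations of $\R^n$ and of manifold points.
\end{abstract}
\tableofcontents

\section*{Introduction}
One of the best known applications of the Abresch-Gromoll inequality \cite{AG} is Perelman's theorem \cite{Pe} that almost equality in Bishop's volume estimate determines the topology. For every $n\geq 2$ there is $\eps(n)>0$ such that a complete Riemannian $n$-manifold $M$ with
\begin{equation}\label{eq:closed}
{\rm Ric}\geq n-1,\qquad {\rm vol}(M)\geq(1-\eps(n))\,{\rm vol}(S^n)
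\end{equation}
is homeomorphic to $S^n$, while one with
\begin{equation}\label{eq:open}
{\rm Ric}\geq 0,\qquad {\rm vol}(B_r(x))\geq(1-\eps(n))\,\omega_nr^n\quad\forall r>0
\end{equation}
is contractible. Here $\omega_n$ is the volume of the Euclidean unit ball. Cheeger and Colding \cite{CC} strengthened the conclusions to `diffeomorphic to $S^n$' and `diffeomorphic to $\R^n$'.

The dimension enters every step of these proofs: it appears in the exponent of the excess estimate, in the doubling constant and in Reifenberg's theorem. Munn \cite{Mu} extracted from Perelman's argument explicit thresholds, depending on $k$ and $n$, for the vanishing of $\pi_k(M)$. On the other hand, a covering argument shows that a volume ratio above $1/2$ gives $\pi_1(M)=0$ in every dimension (see \cite{An}). It is therefore natural to ask whether $\eps(n)$ really has to tend to $0$.

\bigskip

The question also makes sense without a smooth structure. Gigli and Mosconi \cite{GM} established the Abresch-Gromoll inequality on infinitesimally Hilbertian $CD(K,N)$ spaces, now called $RCD(K,N)$ spaces, as a first step towards understanding how Euclidean such spaces are. For the non-collapsed spaces of De Philippis and Gigli \cite{DG}, whose reference measure is the Hausdorff measure $\Haus^N$, the topological side of this problem is governed by the density
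\[
\vartheta(x):=\lim_{r\downarrow0}\frac{\Haus^N(B_r(x))}{\omega_Nr^N}\leq 1.
\]
Points with $\vartheta\geq1-\eps(N)$ are manifold points, and the sphere theorem holds with a constant $\eps(N)$: see Kapovitch-Mondino \cite{KM} and Honda-Mondello \cite{HM}. Bi-Lipschitz charts around points with $\vartheta=1$ have recently been announced in \cite{OA}.

We show that the dimension plays no role in these thresholds.

\begin{main}
There is a universal constant $\eps>0$ such that the following hold for every integer $N\geq2$.
\begin{itemize}
\item[i)] If $(X,\sfd,\Haus^N)$ is an $RCD(0,N)$ space and $\Haus^N(B_r(x))\geq(1-\eps)\omega_Nr^N$ for some $x$ and all $r>0$, then there is a homeomorphism $U:X\to\R^N$ with harmonic components. If $X$ is a smooth Riemannian manifold, $U$ is a diffeomorphism.
\item[ii)] If $(X,\sfd,\Haus^N)$ is an $RCD(N-1,N)$ space and $\Haus^N(X)\geq(1-\eps)\Haus^N(S^N)$, then $X$ is homeomorphic to $S^N$. If $X$ is a smooth Riemannian manifold, it is diffeomorphic to the standard sphere.
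\item[iii)] If $(X,\sfd,\Haus^N)$ is an $RCD(K,N)$ space, $K\in\R$, then every point with $\vartheta(x)\geq1-\eps$ has a neighbourhood homeomorphic to $\R^N$.
\end{itemize}
\end{main}

Some remarks on the statement:
\begin{itemize}
\item To our knowledge it is new already for smooth manifolds: in \eqref{eq:closed} and \eqref{eq:open} one can take $\eps(n)$ independent of $n$. For sectional curvature pinching, the corresponding step was made by Sugimoto-Shiohama \cite{SS} and Ruh \cite{Ru}. For area minimizing hypercones, a density bound independent of the dimension is due to Ilmanen-White \cite{IW}.
\item The form of the result is optimal, in the sense that the threshold $1-\eps$ must also stay away from $0$. Indeed, by Stirling's formula the volume of $S^p\times S^p$ with ${\rm Ric}=2p-1$, divided by that of $S^{2p}$, tends to $\sqrt{2/e}$. Thus $\eps\leq1-\sqrt{2/e}$. The constant given by the proof is computable but very small, and we do not determine the best one.
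\item We never prove that $X$ is Gromov-Hausdorff close to the model space. Reifenberg's theorem is used only qualitatively, near points of density $1$, to see that an injective map into $\R^N$ is open.
\end{itemize}

The proof replaces balls by heat kernels, whose Poincar\'e and logarithmic Sobolev constants do not depend on $N$. Call a solution of the heat equation almost linear if its Dirichlet energy, weighted by the heat kernel, is almost constant between two scales. The volume assumption says that the entropy of the heat kernel is within a small additive constant of the Euclidean one. From this we deduce three facts:
\begin{itemize}
\item[1)] An almost linear function stays almost linear at smaller scales, and even improves.
\item[2)] An almost linear function can be continued to larger scales.
\item[3)] Almost linear functions separate points.
\end{itemize}
Facts (1) and (2) produce $N$ harmonic functions that are non-degenerate at every point and scale, and (3) shows that they define an injective map. The main difficulty is in (1), where errors coming from $N$ different directions must not add up. The entropy bounds the \emph{sum} of these $N$ errors at a point chosen at random according to the heat kernel. A matrix-valued Poincar\'e inequality turns this bound into a spectral gap at that point, and averaging over the random point gives an inequality at every point. Fact (3) comes from the sharp logarithmic Sobolev inequality applied to the average of two heat kernels.

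Several ideas are borrowed. Harmonic maps as Reifenberg charts, and the propagation of their non-degeneracy across scales, come from Cheeger-Jiang-Naber \cite{CJN}; see also Huang-Huang \cite{HH}. In those works the smallness assumptions depend on the dimension. The entropy formula is Ni's \cite{Ni}. The identity in Lemma \ref{le:good} is the static case of a formula of Bamler \cite{Ba}. The computation in Lemma \ref{le:up} is of parabolic frequency type (compare \cite{CM}), and the matrix estimate in Lemma \ref{le:rank} is the infinitesimal form of the Araki-Yamagami inequality \cite{AY}.

\bigskip

Section \ref{se:pre} lists the known results that we use. Facts (1) and (2) are proved in Section \ref{se:lin}. In Section \ref{se:top} we prove (3) and the Main Theorem.

\section{Preliminaries}\label{se:pre}
\subsection{Non-collapsed spaces}
We refer to \cite{AGS,GM,Gi} for $RCD$ spaces and their calculus. Throughout, $N\geq2$ and $\mm=\Haus^N$. Norms of tensors and matrices are Hilbert-Schmidt norms. We need the following properties of a non-collapsed $RCD(K,N)$ space.
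\begin{itemize}
\item[(a)] If $K=0$ then $\mm(B_r(x))\leq\omega_Nr^N$. Pointed Gromov-Hausdorff limits with a uniform lower volume bound are non-collapsed, and the measures converge \cite{DG}.
\item[(b)] The tangent module has a measurable orthonormal basis $e_1,\dots,e_N$, and $\tr\Hess v=\Delta v$ for test functions $v$ \cite{DG,Ha}.
\item[(c)] If $\vartheta>1/2$ on an open set $\Omega$, so that no tangent cone there is a half-space, then $\Omega$ is a topological $N$-manifold outside a relatively closed set $S$ of Hausdorff dimension at most $N-2$ \cite{DG,KM}.
\end{itemize}

\begin{lemma}[Invariance of domain]\label{le:open}
Let $\Omega$ be as in (c). Every injective locally Lipschitz map $U:\Omega\to\R^N$ is open.
\end{lemma}
\begin{proof}
Let $B$ be an open ball centered at $x$ with $\overline B\subset\Omega$, and let $O$ be an open Euclidean ball centered at $U(x)$ and disjoint from $U(\partial B)$. The compact set $\Sigma:=U(S\cap\overline B)$ is $\Haus^{N-1}$-negligible, so $O\setminus\Sigma$ is connected and dense in $O$. Its subset $(U(\overline B)\cap O)\setminus\Sigma=U(B\setminus S)\cap O$ is non-empty and relatively closed, and it is open by Brouwer's theorem. Hence $O\subset U(\overline B)$, and so $O\subset U(B)$.
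\end{proof}

Until Section \ref{se:main} we work under the assumption that
\begin{equation}\label{eq:A}
(X,\sfd,\Haus^N)\text{ is an $RCD(0,N)$ space with }\ \mm(B_r(x))\geq e^{-\Lambda}\omega_Nr^N\quad\forall x\in X,\ r>0.
\end{equation}
Here $\Lambda>0$ is smaller than a universal constant $\Lambda_0<\log 2$, which will be decreased finitely many times. We denote by $c,C$ positive universal constants, and by $\Psi$ non-negative quantities which depend \emph{only on $\Lambda$} and tend to $0$ with it. Constants that are allowed to depend on $N$ or on other data are denoted by $C_*$. They only enter qualitative arguments, and never affect $\Lambda_0$.

\subsection{Heat flow}
Let $P_t$ be the heat semigroup, $p_t$ its kernel and $\nu_{x,t}:=p_t(x,\cdot)\mm$. When the base point $x$ is understood we write
\[
q_t=e^{-f_t}:=p_t(x,\cdot),\qquad \nu_t:=\nu_{x,t},\qquad \av{v}_t:=\int v\,\d\nu_t,\qquad\|v\|_t^2:=\av{v^2}_t,
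\]
and $\Var_t$ for the variance with respect to $\nu_t$.

The following inequalities are free of the dimension \cite{AGS,Sa}:
\begin{gather}
|\nabla P_tv|\leq P_t|\nabla v|,\qquad 2t|\nabla P_tv|^2\leq P_t(v^2)-(P_tv)^2,\label{eq:BE}\\
\Var_t(v)\leq2t\av{|\nabla v|^2}_t,\qquad \av{v^2\log v^2}_t-\av{v^2}_t\log\av{v^2}_t\leq4t\av{|\nabla v|^2}_t.\label{eq:PI}
\end{gather}
They imply direct and reverse hypercontractivity (see \cite{BBG}): if $0<s<t$, $s(b-1)=t(a-1)$ and $v\geq0$, then
\begin{equation}\label{eq:hyp}
\|P_{t-s}v\|_{L^b(\nu_s)}\leq\|v\|_{L^a(\nu_t)}\ \text{ if }a>1,\qquad
\|P_{t-s}v\|_{L^b(\nu_s)}\geq\|v\|_{L^a(\nu_t)}\ \text{ if }a<1.
\end{equation}
Indeed, for $v$ bounded away from $0$ and $\infty$, the second inequality in \eqref{eq:PI} says that the derivative of $s\mapsto\|P_{t-s}v\|_{L^{b(s)}(\nu_s)}$ has the sign of $a-1$.

For qualitative purposes we use the Gaussian estimates of \cite{JLZ}: for every $\sigma\in(0,1)$,
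\begin{equation}\label{eq:gauss}
C_*^{-1}t^{-\frac N2}e^{-\frac{\sfd^2(x,y)}{(4-\sigma)t}}\leq p_t(x,y)\leq C_*t^{-\frac N2}e^{-\frac{\sfd^2(x,y)}{(4+\sigma)t}}.
\end{equation}
The upper bound also holds for $t^{1/2}|\nabla p_t|$ and $t|\partial_tp_t|$, and hence, by the semigroup law, for $t^{3/2}|\nabla\partial_tp_t|$. In particular $p_s(y,\cdot)/q_T\in L^2(\nu_T)$ for $0<s\leq T$, and
\begin{equation}\label{eq:ratio}
\|p_s(y,\cdot)/q_T\|_T\leq C_*e^{C_*\sfd^2(x,y)/T},\qquad T/2\leq s\leq T.
\end{equation}

The Bochner inequality of \cite{Sa,Gi}, tested against $q_t$, reads
\begin{equation}\label{eq:boch}
\av{|\Hess v|^2}_t\leq \mathcal B_t(v):=\av{\tfrac12\nabla f_t\cdot\nabla|\nabla v|^2-\nabla v\cdot\nabla\Delta v}_t.
\end{equation}
We shall apply it to $f_t$, to $P_su$ and to $P_su/q_t$ (the last with $s<t$), where $u$ is Lipschitz with bounded support. These are locally test functions. By the Gaussian estimates they are $O(e^{\sigma\sfd^2(x,\cdot)})$ for every $\sigma>0$, locally uniformly in time, and so are $|\nabla v|$, $\Delta v$, $\partial_tv$ and $|\nabla\partial_tv|$. Thus \eqref{eq:boch}, and all the integrations by parts and differentiations under the integral sign below, are justified by inserting the cut-off functions with bounded gradient and Laplacian of \cite{MN}.

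\begin{definition}[Solutions and their energy]
A solution on $[0,T]$ based at $x$ is a family $w_t:=P_{T-t}w$, $t\in[0,T]$, with $w\in L^2(\nu_{x,T})$. Its energy is
\[
\E_w(t):=\av{|\nabla w_t|^2}_t,\quad 0<t<T,\qquad\qquad \E_w(0):=\lim_{t\downarrow0}\E_w(t).
\]
\end{definition}
The parameter $t$ runs backwards for the heat equation, and $\sqrt t$ should be thought of as the scale. The mean $\av{w_t}_t$ is constant, $\E_w$ is continuous and non-decreasing, and
\begin{equation}\label{eq:var}
\Var_t(w_t)=2\int_0^t\E_w(s)\,\d s,\qquad\text{so that}\qquad\E_w(t)\leq\frac{\|w\|_T^2}{2(T-t)}.
\end{equation}
For $w$ Lipschitz with bounded support this follows by differentiation, which also gives
\begin{equation}\label{eq:diss}
\E_w'(t)=2\mathcal B_t(w_t)\geq2\av{|\Hess w_t|^2}_t.
\end{equation}
The general case follows by density, since \eqref{eq:var} shows that $w\mapsto\E_w(t)$ is a continuous quadratic form. Notice that for $s\leq t$ the difference $\E_w(t)-\E_w(s)$ is a non-negative quadratic form in $w$.

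For $0<t<T$ the contraction $P_{T-t}:L^2(\nu_T)\to L^2(\nu_t)$ is compact: it maps weakly convergent sequences to sequences which converge pointwise and which, by \eqref{eq:hyp}, are bounded in $L^b(\nu_t)$ for some $b>2$. Its adjoint is
\[
P^*_{t,T}h:=\frac{P_{T-t}(hq_t)}{q_T}.
\]

\subsection{Entropy}
For a probability density $\rho$ put $\mathsf S(\rho):=-\int\rho\log\rho\,\d\mm$, $\mathsf F(\rho):=\int|\nabla\rho|^2/\rho\,\d\mm$ and
\[
\W(\rho,t):=\mathsf S(\rho)+t\mathsf F(\rho)-\tfrac N2\log(4\pi t)-N,\qquad
\Nash(x,t):=\mathsf S(p_t(x,\cdot))-\tfrac N2\log(4\pi et).
\]
Under \eqref{eq:A}, the sharp logarithmic Sobolev inequality of Balogh-Krist\'aly-Tripaldi \cite{BKT} states that $-\mathsf S(\rho)\leq\frac N2\log\frac{\mathsf F(\rho)}{2\pi eN}+\Lambda$. Since $\log a\leq a-1$, it gives
\begin{equation}\label{eq:LSI}
\W(\rho,t)\geq-\Lambda,\qquad\forall t>0.
\end{equation}
This is the only quantitative use that we make of the lower volume bound.

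\begin{proposition}[Entropy pinching]
Let $x\in X$ and $A_t:=\Hess f_t-\frac1{2t}\Id$. Then
\begin{equation}\label{eq:pinch}
-\Lambda\leq\W(q_t,t)\leq\Nash(x,t)\leq0\quad\forall t>0,\qquad\qquad\int_0^\infty t\av{|A_t|^2}_t\,\d t\leq\frac\Lambda2.
\end{equation}
\end{proposition}
\begin{proof}
The Li-Yau inequality \cite{Ji} gives $t\mathsf F(q_t)\leq N/2$, that is $\W\leq\Nash$. The Laplacian comparison (see \cite{GM}) gives $\av{\sfd^2(x,\cdot)}_t\leq2Nt$, and (a) gives $\int e^{-\sfd^2(x,\cdot)/4t}\d\mm\leq(4\pi t)^{N/2}$. By Jensen's inequality $\mathsf S(q_t)\leq\frac N2+\frac N2\log(4\pi t)$, that is $\Nash\leq0$.

From $\partial_tf=\Delta f-|\nabla f|^2$ we get $\frac\d{\d t}\mathsf S(q_t)=\mathsf F(q_t)=\av{\Delta f_t}_t$ and $\frac\d{\d t}\mathsf F(q_t)=-2\mathcal B_t(f_t)$. Therefore, by \eqref{eq:boch} and (b),
\[
\frac\d{\d t}\W(q_t,t)\leq-2t\Big\langle|\Hess f_t|^2-\frac{\Delta f_t}t+\frac N{4t^2}\Big\rangle_t=-2t\av{|A_t|^2}_t,
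\]
and it remains to integrate.
\end{proof}

\section{Almost linear functions}\label{se:lin}
\subsection{A spectral gap at most points}
Given finitely many solutions $v^i$ with the same base point, we denote by $\Gamma(t)$ the matrix with entries $\av{\nabla v^i_t\cdot\nabla v^j_t}_t$. It is non-decreasing in $t$ in the sense of quadratic forms. Our first lemma expresses, with a universal constant, the fact that $N+1$ tangent vectors are linearly dependent.

\begin{lemma}[Rank inequality]\label{le:rank}
For any $N+1$ solutions $v^0,\dots,v^N$ on $[0,T]$ and any $r\in(0,T)$, the least eigenvalue $\lambda$ of $\Gamma(r)$ satisfies
\[
\lambda\leq9\tr\big(\Gamma(r)-\Gamma(r/2)\big).
\]
\end{lemma}
\begin{proof}
By density we can assume that the $v^i$ are Lipschitz with bounded support. Let $\kappa:=\tr(\Gamma(r)-\Gamma(r/2))$. By \eqref{eq:diss} there is $t\in[r/2,r]$ with
\[
\sum_i\av{|\Hess v^i_t|^2}_t\leq\frac\kappa r.
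\]
Let $G$ be the matrix-valued function $(\nabla v^i_t\cdot\nabla v^j_t)$. Its entries are bounded Sobolev functions, with $\d G_{ij}=\Hess v^i_t(\nabla v^j_t,\cdot)+\Hess v^j_t(\nabla v^i_t,\cdot)$. For $\sigma>0$ put $B_\sigma:=(G+\sigma\Id)^{1/2}$. We claim that
\begin{equation}\label{eq:AY}
|\nabla B_\sigma|^2\leq2\sum_i|\Hess v^i_t|^2,\qquad\mm\text{-a.e.}
\end{equation}
Both sides are invariant under constant orthogonal changes of the $v^i$. Hence at a given point we can assume that $\nabla v^i_t=s_in_i$, where $s_i\geq0$ and the $n_i$ are mutually orthogonal, of length $1$ or $0$. For a tangent vector $e$ put $a_{ij}:=\Hess v^i_t(n_j,e)$. Differentiating $B_\sigma^2=G+\sigma\Id$ we find
\[
(\d B_\sigma(e))_{ij}=\frac{s_ja_{ij}+s_ia_{ji}}{\sqrt{s_i^2+\sigma}+\sqrt{s_j^2+\sigma}},
\]
whose square is at most $a_{ij}^2+a_{ji}^2$. Summing over $i$, $j$ and $e=e_1,\dots,e_N$ gives \eqref{eq:AY}.

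Apply the Poincar\'e inequality \eqref{eq:PI} to each entry of $B_\sigma$, sum, and let $\sigma\downarrow0$. With $B:=G^{1/2}$ and $\bar B:=\av B_t$ we obtain
\begin{equation}\label{eq:B}
\av{|B-\bar B|^2}_t\leq4\kappa.
\end{equation}
It follows that $\bar B^2=\Gamma(t)-\av{(B-\bar B)^2}_t\geq(\lambda-5\kappa)\Id$. By (b), at almost every point there is a unit vector $\xi\in\R^{N+1}$ with $B\xi=0$, so that $|B-\bar B|^2\geq|\bar B\xi|^2\geq\lambda-5\kappa$. Together with \eqref{eq:B} this gives $\lambda\leq9\kappa$.
\end{proof}

\begin{definition}[Good pairs]
Let $\eta\in(0,\frac1{90}]$. A pair $(y,s)\in X\times(0,\infty)$ is $\eta$-good if there are $N$ solutions $u^1,\dots,u^N$ on $[0,s]$ based at $y$ such that
\[
\Gamma(0)\geq\Id,\qquad\tr\Gamma(s/2)\leq N+\eta.
\]
\end{definition}
Here $\eta$ bounds the sum of the $N$ errors, not their average.

\begin{lemma}[Most pairs are good]\label{le:good}
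Define, for $s>0$ and $\mm$-a.e. $y$,
\[
\Theta_s(y):=N-2s\int\frac{|\nabla_yp_s(y,z)|^2}{p_s(y,z)}\,\d\mm(z).
\]
For every $s>0$ and $\mm$-a.e. $y$ we have $\Theta_s(y)\geq0$, and $(y,s)$ is $\eta$-good if $\Theta_s(y)\leq\eta/4$. Moreover, for every $x\in X$ and $t>0$,
\begin{equation}\label{eq:carleson}
\int_0^t\int\Theta_s\,\d\nu_{x,t-s}\,\frac{\d s}{2s}\leq\Lambda.
\end{equation}
\end{lemma}
\begin{proof}
Choose a jointly measurable version of $\nabla_yp_s(y,z)$, and fix $s$. For a.e. $y$ the functions $h_i(z):=e_i(y)\cdot\nabla_y\log p_s(y,z)$ belong to $L^2(\nu_{y,s})$. Take $y$ as base point. Let $w$ range in a countable set of Lipschitz functions with bounded support which is dense in all the spaces $L^2(\nu_{y,s})$. For a.e. $y$ we have $\av{wh_i}_s=e_i\cdot\nabla P_sw(y)$ for all such $w$, and so \eqref{eq:BE} and \eqref{eq:var} give
\begin{equation}\label{eq:scores}
\sum_{i=1}^N\av{wh_i}_s^2\leq\E_w(0)\leq\frac1s\int_0^s\E_w(r)\,\d r\leq\frac{\|w\|_s^2}{2s}.
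\end{equation}
By density, for these $y$ the inequalities \eqref{eq:scores} hold for all $w\in L^2(\nu_{y,s})$.

After a rotation we can assume that the $h_i$ are mutually orthogonal. Let $m_i:=2s\|h_i\|_s^2$. The choice $w=h_i$ shows that $m_i\leq1$, whence $\Theta_s(y)=\sum_i(1-m_i)\geq0$. Suppose that $\Theta_s(y)\leq\eta/4$ and let $u^i:=2sh_i/m_i$. Then $\av{u^ih_j}_s=\delta_{ij}$, so \eqref{eq:scores} yields $\Gamma(0)\geq\Id$ and
\[
\frac1s\int_0^s\big(\tr\Gamma(r)-N\big)\,\d r\leq\sum_i\Big(\frac1{m_i}-1\Big)\leq\frac\eta2.
\]
The integrand is non-negative and non-decreasing, so it is at most $\eta$ for $r=s/2$.

To prove \eqref{eq:carleson}, let $\phi(a):=a\log a$. For each $z\in X$ and $s\in(0,t)$ we have
\[
\frac\d{\d s}\int\phi(p_s(y,z))\,\d\nu_{x,t-s}(y)=-\int\frac{|\nabla_yp_s(y,z)|^2}{p_s(y,z)}\,\d\nu_{x,t-s}(y).
\]
Integrating over $s\in(s_0,t)$ and $z\in X$ we get
\[
\int_{s_0}^t\int\Theta_s\,\d\nu_{x,t-s}\,\frac{\d s}{2s}=\int\Nash(y,s_0)\,\d\nu_{x,t-s_0}(y)-\Nash(x,t).
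\]
The right hand side is at most $\Lambda$ by \eqref{eq:pinch}. Now let $s_0\downarrow0$.
\end{proof}

From now on we fix
\[
\theta:=2^{-60}.
\]

\begin{lemma}[Gap at a good pair]\label{le:gap}
Let $(y,s)$ be $\eta$-good, let $\mathcal U$ be the span of $u^1,\dots,u^N$, and let $w$ be a solution on $[0,s]$ based at $y$. Put $\bar\E_w(r):=\min_{u\in\mathcal U}\E_{w-u}(r)$. Then
\begin{equation}\label{eq:gap}
\bar\E_w(r/2)\leq\tfrac9{10}\,\bar\E_w(r),\qquad0<r\leq s/2,
\end{equation}
and
\begin{equation}\label{eq:local3}
\E_w(r)-\E_w(0)\leq\tfrac19\big(\E_w(s/2)-\E_w(0)\big)+3\eta\,\E_w(s/2),\qquad0<r\leq2\theta s.
\end{equation}
\end{lemma}
\begin{proof}
Given $r\leq s/2$, write $w=u+v$, with $u\in\mathcal U$ and $v$ orthogonal to $\mathcal U$ for the quadratic form $\E(r)$. Then $\E_v(r)=\bar\E_w(r)$ and $\E_u(r)\leq\E_w(r)$. We claim that
\begin{equation}\label{eq:tenth}
\E_v(r)-\E_v(r/2)\geq\tfrac1{10}\E_v(r).
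\end{equation}
To see this we can assume that $\E_v(r)=1$, and apply Lemma \ref{le:rank} to $v,u^1,\dots,u^N$. It gives $1\leq9(\E_v(r)-\E_v(r/2)+\eta)$, which implies \eqref{eq:tenth} because $\eta\leq\frac1{90}$. Inequality \eqref{eq:gap} follows.

By the definition of good pair, $\E_u(r)-\E_u(0)\leq\eta\E_u(r)\leq\eta\E_w(r)$. Since $\E(r)-\E(0)$ is a non-negative quadratic form, we deduce
\begin{align*}
\E_w(r)-\E_w(0)&\leq2\bar\E_w(r)+2\eta\E_w(r),\\
\bar\E_w(r)\leq10\big(\E_v(r)-\E_v(0)\big)&\leq20\big(\E_w(r)-\E_w(0)\big)+20\eta\E_w(r).
\end{align*}
Now let $r\leq2\theta s=2^{-58}(s/2)$. Use the first inequality at $r$, then $\bar\E_w(r)\leq(\frac9{10})^{58}\bar\E_w(s/2)$, and then the second inequality at $s/2$. As $40(\frac9{10})^{58}\leq\frac19$, we obtain \eqref{eq:local3}.
\end{proof}

\subsection{Passing to smaller scales}
We now average \eqref{eq:local3} over $y$. The outcome holds at every base point.

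\begin{theorem}[Three scales inequality]\label{thm:three}
There is $\beta=C\Lambda^{1/3}$ such that for every $x\in X$, every solution $w$ on $[0,T]$ based at $x$ and every $t\in(0,T)$,
\begin{equation}\label{eq:three}
\E_w(\theta t)-\E_w(\theta^2t)\leq\tfrac18\big(\E_w(t)-\E_w(\theta t)\big)+\tfrac\beta3\,\E_w(t).
\end{equation}
\end{theorem}
\begin{proof}
Let $\eta:=\Lambda^{1/3}$. By \eqref{eq:carleson} there is $r\in(0,\theta^2t)$ such that $\av{\Theta_s}_r\leq2\Lambda/\theta^2$, where $s:=t-r\geq t/2$. Hence the set $Z:=\{\Theta_s>\eta/4\}$ satisfies $\nu_r(Z)\leq C\Lambda^{2/3}$.

For a.e. $y$, the function $w_t$ belongs to $L^2(\nu_{y,s})$ and so defines a solution on $[0,s]$ based at $y$. Call its energy $\E^y$. By the semigroup law, and by monotone convergence if $a=0$,
\[
\int\E^y(a)\,\d\nu_r(y)=\E_w(r+a),\qquad0\leq a<s.
\]
Take $a:=\theta t-r\in(0,2\theta s]$. By the Cauchy-Schwarz inequality, \eqref{eq:BE} and \eqref{eq:hyp},
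\[
\int_Z\E^y(a)\,\d\nu_r(y)\leq\nu_r(Z)^{1/2}\av{|\nabla w_{\theta t}|^4}_{\theta t}^{1/2}\leq C\Lambda^{1/3}\E_w(t).
\]
For a.e. $y\notin Z$ we bound $\E^y(a)-\E^y(0)$ by \eqref{eq:local3}. Integrating in $y$ gives
\[
\E_w(\theta t)-\E_w(r)\leq\tfrac19\big(\E_w(t)-\E_w(r)\big)+C\Lambda^{1/3}\E_w(t).
\]
Subtract $\frac19(\E_w(\theta t)-\E_w(r))$ from both sides and recall that $\E_w(r)\leq\E_w(\theta^2t)$.
\end{proof}

We assume from now on that $\beta\leq\frac18$. If $\E_w(t)>0$, we measure how far $w$ is from being linear by
\[
\delta_w(t):=1-\frac{\E_w(\theta t)}{\E_w(t)}\in[0,1].
\]
An upper bound on $\delta_w(t)$ will always include the assertion that $\E_w(t)>0$. If $\delta_w(t)\leq\frac12$, then \eqref{eq:three} gives $\delta_w(\theta t)\leq\frac14\delta_w(t)+\frac23\beta$. By induction,
\begin{equation}\label{eq:down}
\delta_w(t)\leq\tfrac12\qquad\Longrightarrow\qquad\delta_w(\theta^kt)\leq4^{-k}\delta_w(t)+\beta\leq\tfrac14,\quad\forall k\geq1.
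\end{equation}

\begin{corollary}[At most $N$ almost linear functions]\label{cor:atmost}
Let $V$ be an $(N+1)$-dimensional space of solutions on $[0,T]$ based at $x$, and let $t\in(0,T)$. Then there is $w\in V\setminus\{0\}$ with $\E_w(\theta t)\leq\frac12\E_w(t)$.
\end{corollary}
\begin{proof}
Otherwise the form $\E(\theta t)-\frac12\E(t)$ is positive definite on $V$. This condition is open, so we can assume that $V$ consists of Lipschitz functions with bounded support. The energies are then continuous in the base point, and the condition holds at all $y$ near $x$. By Lemma \ref{le:good} and the divergence of $\int_0\d s/s$, one of these points belongs to a $\frac1{90}$-good pair $(y,s)$ with $s<t$. Take $y$ as base point.

For each large $k$ choose $w\in V$ with $\E_w(t)=1$ which is orthogonal to $\mathcal U$ for the form $\E(\theta^kt)$. Then \eqref{eq:down} and \eqref{eq:gap} give
\[
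2^{-k}\leq\E_w(\theta^kt)=\bar\E_w(\theta^kt)\leq C_*(\tfrac9{10})^{60k},
\]
with $C_*$ depending only on $t/s$. This is absurd for large $k$.
\end{proof}

\subsection{Passing to larger scales}
Let
\[
R:=2\theta^{-8},\qquad\delta_0:=10^{-4},
\]
and notice that $\log R\leq334$. The point of the next lemma is that the loss is only logarithmic in the ratio of the scales, so that \eqref{eq:down} can make up for it.

\begin{lemma}[Continuation]\label{le:up}
Let $x\in X$, $t_0>0$, and let $h\in L^2(\nu_{t_0})$ be locally Lipschitz with $2t_0\av{|\nabla h|^2}_{t_0}\leq(1+\delta_0)\|h\|_{t_0}^2$. Then
\[
R\,\|P^*_{t_0,Rt_0}h\|_{Rt_0}^2\geq(1-\delta_0\log R-\Psi)\|h\|_{t_0}^2.
\]
\end{lemma}
\begin{proof}
By scaling we can assume that $t_0=1$ and $\|h\|_1=1$. Let $M:=\Lambda^{-1/4}$ and $\tau:=3/\log M$. By \eqref{eq:PI} we have $\av{h^2\log h^2}_1\leq4$, so that $\int_{\{|h|>M\}}h^2\,\d\nu_1<\tau$. Truncating $h$ at $\pm M$ and multiplying by a cut-off function, we find a Lipschitz function $k_1$ with bounded support such that
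\[
|k_1|\leq M,\qquad\|h-k_1\|_1^2\leq\tau,\qquad1-\tau\leq\|k_1\|_1^2\leq1,\qquad2\av{|\nabla k_1|^2}_1\leq1+\delta_0+\tau.
\]
For $t>1$ let $k=k_t:=P^*_{1,t}k_1$. Then $|k|\leq M$ and
\[
\partial_tk=-Lk-\nabla f\cdot\nabla k,\qquad\text{where}\quad Lk:=-\Delta k+\nabla f\cdot\nabla k
\]
is symmetric in $L^2(\nu_t)$. Put
\[
H:=\av{k^2}_t\leq1,\qquad I:=\av{|\nabla k|^2}_t,\qquad J:=\av{(Lk)^2}_t,\qquad Q:=\av{A_t(\nabla k,\nabla k)}_t.
\]
The functions $H$ and $I$ are continuous at $t=1$, by the continuity of the heat flow in $W^{1,2}$ and the Gaussian estimates. Integrating by parts we find $H'=-2I$ and
\begin{align*}
I'&=\av{\nabla f\cdot\nabla|\nabla k|^2}_t-2J-2\av{\nabla k\cdot\nabla(\nabla f\cdot\nabla k)}_t\\
&=-2J-2\av{\Hess f(\nabla k,\nabla k)}_t=-2J-\frac It-2Q.
\end{align*}
Therefore $D:=2tI-H$ satisfies
\begin{equation}\label{eq:freq}
(tH)'=-D,\qquad(tD)'=-Y^2-4t^2Q,\qquad\text{where}\quad Y:=\|2tLk-k\|_t.
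\end{equation}

We estimate $Q$. Since $\mathcal B_t(k)=J-\av{\Hess f(\nabla k,\nabla k)}_t$, inequality \eqref{eq:boch} gives $\av{|\Hess k|^2}_t\leq J+|Q|$. The identity
\[
\av{|\nabla k|^4}_t=\av{k\,Lk\,|\nabla k|^2-2k\Hess k(\nabla k,\nabla k)}_t
\]
then yields $\av{|\nabla k|^4}_t^{1/2}\leq M(3\sqrt J+2\sqrt{|Q|})$. With $a:=M\av{|A_t|^2}_t^{1/2}$ we get $|Q|\leq a(3\sqrt J+2\sqrt{|Q|})$, and so $|Q|\leq6a\sqrt J+4a^2$. As $2t\sqrt J\leq Y+1$, it follows from \eqref{eq:freq} that
\[
(tD)'\leq-Y^2+12ta(Y+1)+16t^2a^2\leq52t^2a^2+12ta.
\]
By \eqref{eq:pinch}, $\int_1^Rt^2a^2\,\d t\leq RM^2\Lambda=R\sqrt\Lambda$. Since $D(1)\leq\delta_0+2\tau$, we conclude that $tD\leq\delta_0+\Psi$ on $[1,R]$. The first identity in \eqref{eq:freq} now gives
\[
RH(R)\geq1-\tau-(\delta_0+\Psi)\log R.
\]
Finally, $P^*_{1,R}$ is a contraction, so $\|P^*_{1,R}h\|_R^2\geq H(R)-2\sqrt\tau$.
\end{proof}

\begin{proposition}[$N$ almost linear functions at large scales]\label{prop:large}
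There are $x\in X$ and $t_0>0$ with the following property. For each $j\geq8$ there is an $N$-dimensional space of solutions on $[0,2\theta^{-j}t_0]$, based at $x$ and with zero mean, whose non-zero elements satisfy $\delta_w(\theta^{-j}t_0)\leq\frac14$.
\end{proposition}
\begin{proof}
By Lemma \ref{le:good} there is a $\delta_0$-good pair $(x,2t_0)$. Say that $t$ is admissible if $L^2(\nu_t)$ contains an $N$-dimensional space $V$ of locally Lipschitz functions with zero mean, on which
\[
2t\av{|\nabla h|^2}_t\leq(1+\delta_0)\|h\|_t^2.
\]
By \eqref{eq:var}, the functions $u^i_{t_0}-\av{u^i_{t_0}}_{t_0}$ show that $t_0$ is admissible. It is enough to prove that if $t$ is admissible, then a space of solutions as in the statement exists on $[0,Rt]$, and $t/\theta$ is admissible.

Let $T:=Rt$ and $\kappa:=400\delta_0$. If $\Lambda_0$ is small, Lemma \ref{le:up} shows that for $h\in V\setminus\{0\}$ the function $w:=P^*_{t,T}h$ satisfies $R\|w\|_T^2\geq(1-\kappa)\|h\|_t^2$. Thus these $w$ form, with $0$, an $N$-dimensional space of solutions with zero mean. From $\|w\|_T^2=\av{hw_t}_t\leq\|h\|_t\|w_t\|_t$ we deduce $R\|w_t\|_t^2\geq(1-\kappa)\|w\|_T^2$. In terms of the non-decreasing function $m(s):=\frac1s\int_0^s\E_w=\|w_s\|_s^2/(2s)$, this says that
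\[
m(t)\geq(1-\kappa)m(T)\geq\tfrac{1-\kappa}2\big(\E_w(T/2)+m(t)\big).
\]
Hence $\E_w(\theta T/2)\geq m(t)\geq(1-2\kappa)\E_w(T/2)$, which gives $\delta_w(T/2)\leq2\kappa\leq\frac14$.

Now let $t':=t/\theta=\theta^7T/2$. If $\Lambda_0$ is small, \eqref{eq:down} gives $\delta_w(\theta^kt')\leq2\cdot4^{-7}\kappa+\beta\leq\delta_0/4$ for all $k\geq0$. Consequently
\[
m(t')\geq\sum_{k\geq1}(\theta^{k-1}-\theta^k)\Big(1-\frac{k\delta_0}4\Big)\E_w(t')\geq\Big(1-\frac{\delta_0}2\Big)\E_w(t')>0,
\]
and the functions $w_{t'}$ show that $t'$ is admissible.
\end{proof}

\section{Topological rigidity}\label{se:top}
\subsection{Harmonic coordinates}
Define $\alpha\in(0,1)$ by $\theta^\alpha=\frac34$. Let $\Lin(X)$ be the space, modulo constants, of locally Lipschitz functions $u$ such that
\[
|\nabla u|\leq C_*(1+\sfd(x,\cdot))^\alpha\ \text{ for some $x$ and $C_*$},\qquad\qquad P_tu=u\quad\forall t>0.
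\]
These functions are harmonic, and each of them is a solution, independent of $t$, on any interval and at any base point. A solution on $[0,\infty)$ is a family $(w_t)_{t\geq0}$ which is a solution on every $[0,T]$.

\begin{lemma}[Liouville property]\label{le:liou}
Let $w$ be a solution on $[0,\infty)$ with $\E_w(t)\leq C_*(1+t)^\alpha$. Then $w_t$ does not depend on $t$ and belongs to $\Lin(X)$.
\end{lemma}
\begin{proof}
For $T\geq2t$, \eqref{eq:BE} and \eqref{eq:ratio} give $|\nabla w_t|(y)\leq C_*e^{C_*\sfd^2(x,y)/T}\E_w(T)^{1/2}$. Choosing $T$ comparable to $1+t+\sfd^2(x,y)$ we get $|\nabla w_t|(y)\leq C_*(1+t+\sfd^2(x,y))^{\alpha/2}$. For fixed $y$ and $t$, and for large $r$, it follows that
\[
|\partial_tw_t(y)|\leq\int|\partial_rp_r(y,z)|\,|w_{t+r}(z)-w_{t+r}(y)|\,\d\mm(z)\leq C_*r^{\frac{\alpha-1}2}.
\]
Let $r\to\infty$.
\end{proof}

The growth assumption will be checked as follows. If $\delta_w(\theta^{-j})\leq\frac14$ for some $j\geq0$, then by \eqref{eq:down} the same holds at all smaller powers of $\theta$. As $\E_w(1)\leq\frac43\E_w(\theta)\leq\Var_1(w_1)$ by \eqref{eq:var}, we obtain
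\begin{equation}\label{eq:growth}
\E_w(t)\leq2(1+t)^\alpha\Var_1(w_1),\qquad\forall t\leq\theta^{-j}.
\end{equation}

\begin{proposition}[Existence and non-degeneracy]\label{prop:lin}
The space $\Lin(X)$ has dimension $N$, and its non-zero elements satisfy $\delta_u(t)\leq\beta$ at every base point and for every $t>0$.
\end{proposition}
\begin{proof}
Let $u\in\Lin(X)$ be non-constant, and fix a base point and $t>0$. We have $0<\E_u(\theta^{-k}t)\leq C_*(4/3)^k$, so $\delta_u(\theta^{-k}t)\leq\frac12$ for infinitely many $k$. By \eqref{eq:down}, $\delta_u(t)\leq\beta$. Corollary \ref{cor:atmost} then gives $\dim\Lin(X)\leq N$.

For the opposite inequality, rescale so that $t_0=1$ in Proposition \ref{prop:large}. In the $j$-th space choose solutions $w^{j,1},\dots,w^{j,N}$ whose values at time $1$ are orthonormal in $L^2(\nu_1)$. By \eqref{eq:growth} and \eqref{eq:var}, for every $T$ the functions $w^{j,i}_T$ are bounded in $L^2(\nu_T)$ as $j\to\infty$. The operators $P_{T-t}$ are compact, so a subsequence converges in $L^2(\nu_t)$ for every $t>0$. The limits are solutions on $[0,\infty)$ which satisfy \eqref{eq:growth} for all $t$, have zero mean, and are orthonormal at time $1$. By Lemma \ref{le:liou} they are $N$ independent elements of $\Lin(X)$.
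\end{proof}

\subsection{Separation of points}
We first show that whatever is not detected by $\Lin(X)$ decays faster than $t^{-1/2}$.

\begin{lemma}[Fast decay]\label{le:fast}
Let $h\in L^2(\nu_t)$ be orthogonal to the constants and to $\Lin(X)$. Then, for every integer $m\geq1$ and $T:=2\theta^{-m}t$,
\[
T\,\|P^*_{t,T}h\|_T^2\leq2t\,(\tfrac34)^m\|h\|_t^2.
\]
\end{lemma}
\begin{proof}
Let $s\in(0,T)$, and let $v$ be a solution on $[0,T]$ with $\E_v(s)=1$ which is orthogonal to $\Lin(X)$ for the form $\E(s)$. Consider the non-negative quadratic form $\mathcal D:=\E(s)-\E(\theta s)$. By Corollary \ref{cor:atmost} and Proposition \ref{prop:lin} there are $a\in\R$ and $u\in\Lin(X)$, not both zero, such that
\[
\tfrac12\big(a^2+\E_u(s)\big)\leq\mathcal D_{av+u}\leq\big(|a|\sqrt{\mathcal D_v}+\sqrt{\beta\E_u(s)}\big)^2\leq(\mathcal D_v+\beta)\big(a^2+\E_u(s)\big).
\]
Hence $\E_v(\theta s)\leq\frac34$. Iterating, and using \eqref{eq:var}, for every $w\in L^2(\nu_T)$ we get
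\[
\min_{u\in\Lin(X)}\E_{w-u}(t)\leq(\tfrac34)^m\E_w(T/2)\leq(\tfrac34)^m\frac{\|w\|_T^2}T.
\]
If $u$ is the minimizer, then $\av{wP^*_{t,T}h}_T^2=\av{(w_t-u)h}_t^2\leq2t\,\E_{w-u}(t)\|h\|_t^2$ by \eqref{eq:PI}. The claim follows by duality.
\end{proof}

On the other hand, \eqref{eq:LSI} prevents the difference of two heat kernels from decaying fast.

\begin{theorem}[Separation]\label{thm:sep}
Let $x\neq y$. There is $t_*>0$ such that $\int\min\{p_{t_*}(x,\cdot),p_{t_*}(y,\cdot)\}\,\d\mm=\frac12$, and for any such $t_*$ there is a non-constant $u\in\Lin(X)$ with
\[
|u(y)-u(x)|^2\geq c\,\Var_{8t_*}(u),
\]
the variance being taken with base point $x$.
\end{theorem}
\begin{proof}
Let $q_t:=p_t(x,\cdot)$ and $\tilde q_t:=p_t(y,\cdot)$. The continuous function $t\mapsto\int\min\{q_t,\tilde q_t\}\,\d\mm$ tends to $0$ as $t\downarrow0$, by \eqref{eq:gauss}, and to $1$ as $t\to\infty$, by the second inequality in \eqref{eq:BE}. So $t_*$ exists. Put $t_1:=8t_*$ and $h_t:=\tilde q_t/q_t-1$.

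\smallskip
\noindent{\bf Step 1:} $\|h_{t_1}\|_{t_1}^2\leq16$.

Let $E$ be a Borel set of positive measure and $g:=P_{7t_*}\chi_E$. The reverse inequality in \eqref{eq:hyp}, with base point $y$, $a=\frac34$ and $b=-1$, gives $\int g^{-1}\,\d\nu_{y,t_*}\leq\nu_{y,t_1}(E)^{-4/3}$. By the Cauchy-Schwarz inequality and the choice of $t_*$,
\[
\frac14\leq\int g\,\d\nu_{x,t_*}\int g^{-1}\,\d\nu_{y,t_*}\leq\nu_{x,t_1}(E)\,\nu_{y,t_1}(E)^{-4/3}.
\]
For $E:=\{\tilde q_{t_1}>\lambda q_{t_1}\}$ we have $\nu_{y,t_1}(E)\geq\lambda\nu_{x,t_1}(E)$, and so $\nu_{x,t_1}(E)\leq64\lambda^{-4}$. Therefore $\|h_{t_1}\|_{t_1}^2\leq\int_0^\infty2\lambda\min\{1,64\lambda^{-4}\}\,\d\lambda=16$.

\smallskip
\noindent{\bf Step 2:} $T\|h_T\|_T^2\geq t_*/4-2\Lambda T$ for every $T\geq t_*$.

Let $\rho_t:=\frac12(q_t+\tilde q_t)$, and consider the Jensen-Shannon divergence
\[
\mathcal J(t):=\mathsf S(\rho_t)-\tfrac12\mathsf S(q_t)-\tfrac12\mathsf S(\tilde q_t)=\tfrac12{\rm Ent}(q_t|\rho_t)+\tfrac12{\rm Ent}(\tilde q_t|\rho_t),
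\]
where ${\rm Ent}$ is the relative entropy. Along the heat flow the derivative of $\mathsf S$ is $\mathsf F$. Hence, by \eqref{eq:LSI} and \eqref{eq:pinch},
\[
(t\mathcal J)'=\W(\rho_t,t)-\tfrac12\W(q_t,t)-\tfrac12\W(\tilde q_t,t)\geq-\Lambda.
\]
Pinsker's inequality gives $\mathcal J(t_*)\geq\frac18$, while
\[
\mathcal J(T)=\tfrac12{\rm Ent}(\tilde q_T|q_T)-{\rm Ent}(\rho_T|q_T)\leq\tfrac12\|h_T\|_T^2.
\]
The claim follows by integrating from $t_*$ to $T$.

\smallskip
\noindent{\bf Step 3:} conclusion.

Fix a universal $m$ with $256(\frac34)^m\leq\frac1{64}$, and let $T:=2\theta^{-m}t_1$. The ratio $T/t_*$ is universal. Thus, if $\Lambda_0$ is small, Step 2 gives $T\|h_T\|_T^2\geq t_*/8$. Write $h_{t_1}=u+h'$, where $u\in\Lin(X)$ has zero mean and $h'$ is orthogonal in $L^2(\nu_{t_1})$ to the constants and to $\Lin(X)$. By Lemma \ref{le:fast} and Step 1, $T\|P^*_{t_1,T}h'\|_T^2\leq t_*/64$. Since $h_T=P^*_{t_1,T}h_{t_1}$ and $P^*_{t_1,T}$ is a contraction,
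\[
\|u\|_{t_1}\geq\Big(\frac1{\sqrt8}-\frac18\Big)\sqrt{\frac{t_*}T},
\]
which is a positive universal constant. Finally,
\[
u(y)-u(x)=P_{t_1}u(y)-P_{t_1}u(x)=\av{uh_{t_1}}_{t_1}=\|u\|_{t_1}^2=\Var_{t_1}(u).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:homeo}
Assume \eqref{eq:A} with $\Lambda<\Lambda_0$, and let $u_1,\dots,u_N$ be a basis of $\Lin(X)$. Then $U:=(u_1,\dots,u_N):X\to\R^N$ is a homeomorphism. It is a local diffeomorphism on every open set where $X$ is a smooth Riemannian manifold.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:sep}, $U$ is injective. It is open by Lemma \ref{le:open}, because $\vartheta\geq e^{-\Lambda}>\frac12$. Fix $x$ and let $\sfd(x,y)\to\infty$. Then $t_*\to\infty$ by \eqref{eq:gauss}, and by \eqref{eq:var} the function given by Theorem \ref{thm:sep} satisfies $|u(y)-u(x)|^2\geq c\,t_*\E_u(1)$. As $\E_u(1)^{1/2}$ is a norm on the finite dimensional space $\Lin(X)$, we get $|U(y)|\to\infty$. So $U$ is proper, its image is open and closed, and $U$ is a homeomorphism onto $\R^N$.

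If $X$ is smooth near $x$, then so is $U$. Suppose that a non-constant $u\in\Lin(X)$ has $\d u(x)=0$. Then $|\nabla u|\leq C_*\sfd(x,\cdot)$ on $X$, so $\E_u(\theta^k)\leq C_*\theta^k$. This contradicts the bound $\E_u(\theta^k)\geq(1-\beta)^k\E_u(1)$ of Proposition \ref{prop:lin}. Hence $\d U(x)$ is invertible.
\end{proof}

\subsection{Proof of the Main Theorem}\label{se:main}
Fix $\Lambda:=\Lambda_0/2$ and $\eps>0$ with $1-\eps>e^{-\Lambda}$.

\medskip
\noindent{\bf Proof of (i).} By the Bishop-Gromov inequality the volume bound holds at every center. So \eqref{eq:A} is satisfied, and Corollary \ref{cor:homeo} applies.\qed

\medskip
\noindent{\bf Proof of (ii).} By Ketterer's theorem \cite{Ke}, the Euclidean cone $C(X)$ with the measure $r^N\d r\otimes\Haus^N=\Haus^{N+1}$ is an $RCD(0,N+1)$ space. Balls centered at the vertex $o$ have volume ratio $\Haus^N(X)/\Haus^N(S^N)$, so $C(X)$ satisfies \eqref{eq:A}. Let $U:C(X)\to\R^{N+1}$ be the homeomorphism of Corollary \ref{cor:homeo}, normalized by $U(o)=0$.

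The dilations $z\mapsto e^sz$ of the cone preserve $\Lin(C(X))$, and act on it continuously. Hence there is a matrix $B$ with
\[
U(e^sz)=e^{sB}U(z),\qquad\forall s\in\R,\ z\in C(X).
\]
Since $U$ is onto and continuous at $o$, we have $e^{sB}\to0$ as $s\to-\infty$. So the eigenvalues of $B$ have positive real part, and $\Phi(\xi):=\int_{-\infty}^0|e^{sB}\xi|^2\,\d s$ is a positive definite quadratic form with $\frac\d{\d s}\Phi(e^{sB}\xi)=|e^{sB}\xi|^2$. Every non-zero orbit of $e^{sB}$ thus meets the ellipsoid $\{\Phi=1\}$ exactly once, and transversally. Therefore $U$ induces a homeomorphism between the orbit spaces $(C(X)\setminus\{o\})/\R=X$ and $(\R^{N+1}\setminus\{0\})/\R=\{\Phi=1\}$.

If $X$ is a smooth manifold, then $U$ is a diffeomorphism away from $o$, and so the induced map is a diffeomorphism onto the ellipsoid.\qed

\medskip
\noindent{\bf Proof of (iii).} The threshold has already been fixed, so we are now free to argue by compactness in the given dimension. Let $\vartheta(\bar x)\geq1-\eps$. By a blow-up we mean a pointed limit of $(X,t_i^{-1/2}\sfd,x_i)$ with $x_i\to\bar x$ and $t_i\downarrow0$. By the Bishop-Gromov inequality and (a), every blow-up satisfies \eqref{eq:A}, and $\vartheta>\frac12$ near $\bar x$.

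Solutions, $\E$ and $\delta$ are defined on $X$ as before. The identity in \eqref{eq:var} still holds, $e^{2|K|t}\E_w(t)$ is non-decreasing, and \eqref{eq:PI} and \eqref{eq:hyp} hold with constants which tend to the previous ones under rescaling. We shall use the following stability property. Let $w^i$ be solutions on $[0,T]$ in the rescaled spaces, based at $x_i$ and bounded in $L^2(\nu_{x_i,T})$. Along a subsequence they converge weakly to some $w$ on a blow-up. By the convergence of heat kernels \cite{AHT} and the Gaussian estimates \cite{JLZ}, $w^i_t\to w_t$ locally uniformly for every $t\in[0,T)$. By hypercontractivity the variances converge too. Since these are the primitives of the almost monotone functions $2\E_{w^i}$, and $\E_w$ is continuous, we also have $\E_{w^i}(t)\to\E_w(t)$ for $t\in(0,T)$.

It follows that for all base points close to $\bar x$ and all small $t$, every solution satisfies
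\begin{equation}\label{eq:locdown}
\delta_w(t)\leq\tfrac14\qquad\Longrightarrow\qquad\delta_w(\theta t)\leq\tfrac14.
\end{equation}
Indeed, rescale a sequence of counterexamples so that $t=1$, $\E(1)=1$ and the mean is zero. The limit is a solution on $[0,1]$ in a blow-up, with $\E\leq1$, $\E(\theta)\geq\frac34$ and $\E(\theta^2)\leq\frac34\E(\theta)$. Letting $t\uparrow1$ in \eqref{eq:three} gives $\frac3{16}\leq\frac1{32}+\frac1{24}$, which is false.

Take a tangent cone $Y$ at $\bar x$. Approximate a basis of $\Lin(Y)$ in $L^2(\nu_2)$ by Lipschitz functions with bounded support, and transplant these to the rescalings of $X$. By Proposition \ref{prop:lin} and stability we obtain an arbitrarily small $t_0$ and an $N$-dimensional space $V$ of Lipschitz functions on $X$ with bounded support whose non-zero elements, seen as solutions on $[0,2t_0]$, satisfy $\delta_w(t_0)<\frac14$ at $\bar x$. By continuity and \eqref{eq:locdown}, $\delta_w(\theta^kt_0)\leq\frac14$ for all $k\geq0$, at all base points close to $\bar x$.

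We claim that the Lipschitz map $U:=(w^1_0,\dots,w^N_0)$ defined by a basis of $V$ is injective near $\bar x$. Otherwise there are $x_i\neq y_i$ tending to $\bar x$ such that $w_0(x_i)=w_0(y_i)$ for all $w\in V$. Choose $t_i=\theta^{k_i}t_0$ with $\theta t_i<\sfd^2(x_i,y_i)\leq t_i$, and rescale so that $t_i$ becomes $1$. Subtract the means, and choose a basis of $V$ which is orthonormal at time $1$ with base point $x_i$. These solutions satisfy \eqref{eq:growth} for $t\leq\theta^{-k_i}$, up to a factor $2$. Along a subsequence they therefore converge to $N$ solutions on $[0,\infty)$ in a blow-up $Y'$, and by Lemma \ref{le:liou} and Proposition \ref{prop:lin} the limits form a basis of $\Lin(Y')$. They take the same values at the limits of $x_i$ and $y_i$, which are distinct points. This contradicts Theorem \ref{thm:sep}.

By Lemma \ref{le:open}, $U$ is a homeomorphism from a neighbourhood of $\bar x$ onto an open subset of $\R^N$.\qed

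\end{document}
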